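\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Crit}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\val}{val}

\title{Topological rigidity of the B\"ottcher foliations of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

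\begin{document}

\begin{abstract}
The two escaping sets of a polynomial automorphism of $\C^2$ of positive entropy carry natural holomorphic foliations. We prove that this pair of foliations is always topologically rigid: up to complex conjugation, a homeomorphism matching the pairs of two automorphisms is a polynomial map which conjugates iterates. Lyubich and Robertson had obtained this for conjugacies between small perturbations of hyperbolic quadratic polynomials with connected Julia set.

We deduce that quasiconformally conjugate automorphisms of positive entropy are affinely conjugate, again up to complex conjugation.
\end{abstract}

\maketitle

\section{Introduction}

A complex H\'enon map comes with two holomorphic foliations, one for each direction of time. The subject of this paper is how much of the map they remember. Roughly speaking, the answer is that their topology alone determines it. One consequence is that H\'enon maps have no quasiconformal deformations.

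We call \emph{H\'enon map} a composition $f=f_N\circ\dots\circ f_1$, where $N\geq1$ and
\begin{equation}\label{eq:henon}
f_k(x,y)=(P_k(x)-a_ky,\,x),\qquad a_k\in\C^*,\quad P_k\in\C[x],\quad d_k=\deg P_k\geq2.
\end{equation}
By a theorem of Friedland and Milnor~\cite{FM}, the polynomial automorphisms of $\C^2$ of positive entropy are those which are polynomially conjugate to a H\'enon map. They are called \emph{loxodromic}. For such an $f$, let $U^+$ and $U^-$ be the sets of points with unbounded forward and backward orbit respectively. With $d=d_1\cdots d_N$, the Green functions
\[G^\pm=\lim_{n\to+\infty}d^{-n}\log^+\norm{f^{\pm n}}\]
are positive and pluriharmonic on $U^\pm$, see~\cite{BS1,FS,HOV}. The closed holomorphic forms $\omega^\pm=2\partial G^\pm$ do not vanish there, and define the \emph{B\"ottcher foliations} of Hubbard and Oberste-Vorth~\cite{HOV}. We write $\F^+_f$ and $\F^-_f$ for their restrictions to
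\[W_f=U^+\cap U^-.\]

The two foliations are tangent along a non-empty analytic curve $\Crit\subset W_f$, the \emph{critical locus}. It was introduced by Hubbard as a substitute for the critical points of a polynomial, and studied by Bedford and Smillie~\cite{BS5}. Its global topology was described by Lyubich and Robertson~\cite{LR} and by Firsova~\cite{Fir} for some maps of small Jacobian, and by Firsova, Radu and Tanase~\cite{FRT} on a large set of quadratic horseshoes.

The second theme of the paper is the rigidity of conjugacies. Topological conjugacies are plentiful: Buzzard and Jenkins~\cite{BJ} proved that a hyperbolic H\'enon map is conjugate, on the whole of $\C^2$, to all the nearby maps of its family. On the rigid side, Friedland and Milnor~\cite{FM} showed that $C^1$-conjugate quadratic H\'enon maps are polynomially conjugate, up to complex conjugation. Cantat and Dujardin proved that holomorphic conjugacies between loxodromic automorphisms are polynomial~\cite{CD1}, and treated real-analytic conjugacies under a hypothesis on the multipliers~\cite{CD2}. There are also holomorphic rigidity theorems for objects attached to $U^+$. Bacher~\cite{Bac} showed that the germ at infinity determines a H\'enon map up to affine conjugacy, and Bera and Verma~\cite{BV} described the holomorphic automorphisms of $\C^2$ which preserve $U^+$.

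Lyubich and Robertson~\cite{LR} discovered that the pair of foliations can take the place of any smoothness assumption. They considered maps $(x,y)\mapsto(P(x)-ay,x)$, with $P$ a hyperbolic polynomial with connected Julia set and $a$ small. They proved that a topological conjugacy between two of them which respects both foliations is holomorphic or antiholomorphic near infinity and, in degree two, that it is affine. Their work is perturbative and, as far as we know, the problem has remained open outside this range. We solve it for all loxodromic automorphisms, without even assuming that the map is a conjugacy. A map is called \emph{antipolynomial} or \emph{antiaffine} if its complex conjugate is polynomial or complex affine.

\begin{thm}\label{thm:main}
Let $f$ and $g$ be loxodromic automorphisms of $\C^2$. Let $h\colon W_f\to W_g$ be a continuous injective map which sends each leaf of $\F_f^+$ into a leaf of $\F_g^+$, and each leaf of $\F_f^-$ into a leaf of $\F_g^-$. Then $h$ is the restriction of a polynomial or antipolynomial automorphism $\psi$ of $\C^2$, and $\psi\circ f^m=g^n\circ\psi$ for some $m,n\geq1$.
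\end{thm}

Conversely, any such $\psi$ matches the foliations, so the theorem gives the topological classification of the pairs $(\F^+_f,\F^-_f)$. If $h$ conjugates $f$ to $g$, so does $\psi$, by analytic continuation.

In one variable, an open and dense set of rational maps are quasiconformally conjugate to all their neighbours~\cite{MSS}. Theorem~\ref{thm:main} implies that the opposite holds in $\C^2$, which we regard here as the Euclidean space $\R^4$.

\begin{thm}\label{thm:qc}
Let $f$ and $g$ be loxodromic automorphisms, and let $h\colon W_f\to W_g$ be a quasiconformal homeomorphism with $h\circ f=g\circ h$. Then $h$ is affine or antiaffine. In particular, if $f$ and $g$ are quasiconformally conjugate on $\C^2$, they are conjugate by an affine or antiaffine map.

If $f$ is a H\'enon map, it is enough that $h$ be locally quasiconformal and satisfy, for some $\alpha<2$ and almost every $p$,
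\[\norm{Dh_p}\norm{(Dh_p)^{-1}}\leq C(1+\norm{p})^\alpha.\]
\end{thm}

The last assertion fails for $\alpha=2$, as one sees by taking for $f=g=h$ a quadratic H\'enon map. Our third statement applies to uniformly continuous conjugacies, and to conjugacies at bounded distance from the identity. It shows that those of~\cite{BJ} cannot be chosen of either kind, except in trivial cases.

\begin{thm}\label{thm:coarse}
Let $f$ and $g$ be H\'enon maps, conjugate by a homeomorphism $h$ of $\C^2$ such that $\norm{h(p)-h(q)}\leq C(1+\norm{p-q})$ for all $p,q$. Then $h$ coincides on $W_f$ with an affine or antiaffine conjugacy.
\end{thm}

The proof of Theorem~\ref{thm:main} has three parts. It needs no global description of the critical locus, but only its branches at infinity. Along such a branch, the backward B\"ottcher function is a function of the forward one. We first show that, for every H\'enon map, this function is non-linear on at least one branch. This is easy unless all the $P_k$ are monomials. For monomials, we compare the expansions of the two B\"ottcher functions, using a technique from~\cite{Bac}: the successive factors of $f$ enter these expansions at separate orders. That leaves only compositions of quadratic maps, which we exclude by a $2$-adic argument.

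In the second part, we prove that $h$ is holomorphic or antiholomorphic. The idea of confronting the holonomies of the two foliations on the critical locus is due to Lyubich and Robertson~\cite{LR}. Each holonomy has a real flow as its closure, and $h$ respects both flows. On a non-linear branch, this forces $h$ to be conformal or anticonformal.

Finally, we recover the H\'enon map. At the appropriate part of infinity, the sum of a forward and a backward B\"ottcher function has $P_k$ as its boundary value. Hence the factors of $f$ and $g$ agree one by one up to scaling, and a connectedness argument shows that the scalings fit together.

Section~\ref{sec:bottcher} sets up the B\"ottcher functions. The three parts of the proof occupy Sections~\ref{sec:critical}, \ref{sec:regularity} and~\ref{sec:reconstruction}. Theorems~\ref{thm:qc} and~\ref{thm:coarse} are derived in Section~\ref{sec:qc}.

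\subsection*{Notations} The letter $C$ stands for constants which may change from line to line, and $A\asymp B$ means that $A/B$ and $B/A$ are bounded. When two automorphisms $f$ and $g$ are present, the objects attached to $g$ carry a hat.

\section{B\"ottcher functions}\label{sec:bottcher}

This section collects the estimates on which the rest of the paper relies. For the classical facts quoted in it, see~\cite{BS1,FS,FM,HOV}.

A polynomial change of coordinates multiplies $G^\pm$ by positive constants, so it preserves the foliations. Every H\'enon map is affinely conjugate to one which is \emph{normalized}, meaning that $P_k(x)=x^{d_k}+O(x^{d_k-2})$ for all $k$. Until Section~\ref{sec:qc}, all our automorphisms are normalized H\'enon maps. Extend $(P_k,a_k)$ to an $N$-periodic sequence indexed by $\Z$, and define polynomials $x_k$ on $\C^2$ by $x_0=y$, $x_1=x$ and
\begin{equation}\label{eq:rec}
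x_{k+1}+a_kx_{k-1}=P_k(x_k),\qquad k\in\Z.
\end{equation}
Then $x_k\circ f=x_{k+N}$. Each pair $(x_{k+1},x_k)$ is a system of polynomial coordinates, in which $f$ is the H\'enon map $f_{k+N}\circ\dots\circ f_{k+1}$. We may therefore shift all indices when convenient.

Define positive rational numbers by $D_1=1$ and $D_{k+1}=d_kD_k$, and put $G_k^+=D_kG^+$ and $G_k^-=G^-/D_{k+1}$. The Green functions of $f$ in the coordinates $(x_{k+1},x_k)$ are $G^+_{k+1}$ and $G^-_k$. They are continuous and plurisubharmonic on $\C^2$, they vanish exactly outside $U^+$ and $U^-$ respectively, and
\begin{equation}\label{eq:growth}
\max(G^+_{k+1},G^-_k)\leq\log^+\max(|x_k|,|x_{k+1}|)+C.
\end{equation}

For a large fixed $R$, let
\[V_k^\pm=\left\{|x_k|>R,\ |x_{k\mp1}|<|x_k|^{3/2}\right\}.\]
On $V_k^+$ we have $x_{k+1}/x_k^{d_k}=1+O\left((1+|x_{k-1}|)/|x_k|^2\right)$, and there is a similar estimate for $a_kx_{k-1}/x_k^{d_k}$ on $V_k^-$. So $|x_{k\pm1}|\geq2|x_k|$ on $V_k^\pm$, we have $V_k^\pm\subset V_{k\pm1}^\pm$, and $U^\pm=\bigcup_kV_k^\pm$. The B\"ottcher functions are defined on $V_k^+$ and $V_k^-$ respectively, with principal roots, by
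\begin{equation}\label{eq:product}
\xi_k=x_k\prod_{j\geq k}\left(\frac{x_{j+1}}{x_j^{d_j}}\right)^{1/(d_k\cdots d_j)},\qquad
\eta_k=x_k\prod_{j\leq k}\left(\frac{a_jx_{j-1}}{x_j^{d_j}}\right)^{1/(d_j\cdots d_k)}.
\end{equation}
They satisfy $\xi_{k+1}=\xi_k^{d_k}$, $a_k\eta_{k-1}=\eta_k^{d_k}$ and
\begin{equation}\label{eq:close}
\xi_k=x_k+O\left(\frac{1+|x_{k-1}|}{|x_k|}\right),\qquad\eta_k=x_k+O\left(\frac{1+|x_{k+1}|}{|x_k|}\right).
\end{equation}
Moreover $G_k^+=\log|\xi_k|$, and $G_k^--\log|\eta_k|$ is constant. Thus $\xi_k$ and $\eta_k$ are first integrals of the foliations. When $x_k\to\infty$ with $x_{k-1}=O(x_k)$, respectively $x_{k+1}=O(x_k)$, Cauchy's estimates on bidiscs of radius $|x_k|/2$ give
\begin{equation}\label{eq:diff}
\dd\xi_k=\dd x_k+O(1/|x_k|),\qquad\dd\eta_k=\dd x_k+O(1/|x_k|),
\end{equation}
in the coordinates $(x_k,x_{k-1})$, respectively $(x_k,x_{k+1})$. Finally, by~\eqref{eq:close} and Rouch\'e's theorem, for $|c|$ large the set
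\begin{equation}\label{eq:disc}
\Delta_k(c)=V_k^+\cap\{\xi_k=c,\ |x_{k-1}|\leq|c|\}
\end{equation}
is a graph over the closed disc $\{|x_{k-1}|\leq|c|\}$, on which $x_k$ is a holomorphic function of $(c,x_{k-1})$.

The next lemma says that the description of the leaves in $U^+$ given in~\cite{HOV} is still valid in $W_f$.

\begin{lem}\label{lem:leaves}
The set $W_f$ is connected. Two points $p,q\in W_f$ lie on the same leaf of $\F^+_f$ if and only if $\xi_k(p)=\xi_k(q)$ for all large $k$.
\end{lem}

\begin{proof}
For $|c|$ large, the boundary circle of $\Delta_k(c)$ is contained in $V^-_{k-1}\subset U^-$. By the maximum principle for $G^-$, every component of $\Delta_k(c)\cap\{G^->0\}$ meets this circle. So $\Delta_k(c)\cap W_f$ is connected. Any $p\in W_f$ belongs to $\Delta_k(\xi_k(p))$ for all large $k$, and the ``if'' part follows. For fixed $k$ the union of the boundary circles is connected, so $W_f$ is connected too. Conversely, a path in a leaf is contained in $V_k^+$ for large $k$, and $\xi_k$ is constant along it.
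\end{proof}

We will locate points by means of their Green functions.

\begin{lem}\label{lem:locate}
For every $C_1$ there is $C_2$ with the following property. A point at which $G^+_{k+1}\geq C_2$ and $G_k^-\leq G^+_{k+1}+C_1$ belongs to $V^+_{k+1}$. A point at which $G^-_{k-1}\geq C_2$ and $G_k^+\leq G^-_{k-1}+C_1$ belongs to $V^-_{k-1}$.
\end{lem}

\begin{proof}
We treat the first assertion, the other being symmetric. By~\eqref{eq:growth}, $\max(|x_k|,|x_{k+1}|)$ is large. If the point is not in $V^+_{k+1}$, then $|x_k|$ is large and $|x_{k+1}|\leq|x_k|^{2/3}$. So the point is in $V_k^-$, and $G_k^-=\log|x_k|+O(1)$. On the other hand $|x_{k+2}|\leq C|x_k|^{2d_{k+1}/3}$ by~\eqref{eq:rec}, and~\eqref{eq:growth} gives
\[G^+_{k+1}=G^+_{k+2}/d_{k+1}\leq\tfrac23\log|x_k|+C.\]
This contradicts the hypothesis if $C_2$ is large.
\end{proof}

We close the section with an algebraic remark which will be used twice.

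\begin{lem}\label{lem:periodic}
Let $(b_n)$ and $(c_n)$ be periodic sequences in $\C^*$, and $(e_n)$ a periodic sequence of integers $\geq2$. If a sequence $(\alpha_n)_{n\geq0}$ in $\C^*$ satisfies $\alpha_{n+1}=b_n\alpha_n^{e_n}=c_n\alpha_{n-1}$ for all $n\geq1$, then it is periodic.
\end{lem}

\begin{proof}
Let $L$ be an even common period of the three sequences. The ratios $\zeta_n=\alpha_{n+L}/\alpha_n$ satisfy $\zeta_{n+1}=\zeta_n^{e_n}=\zeta_{n-1}$. So $(\zeta_n)_{n\geq0}$ is $2$-periodic and $\zeta_n^q=1$ for $q=e_1e_2-1$. Hence $\alpha_{n+qL}=\zeta_n^q\alpha_n=\alpha_n$.
\end{proof}

\section{The critical locus at infinity}\label{sec:critical}

We now study $\Crit=\{\omega^+\wedge\omega^-=0\}$ far from the origin. Once an index $k$ is fixed, we abbreviate
\[y=x_k,\quad u=x_{k+1},\quad v=a_kx_{k-1},\quad\xi=\xi_{k+1},\quad\eta=a_k\eta_{k-1}.\]
Then $u+v=P_k(y)$. By~\eqref{eq:close}, the function $\Theta_k=\xi+\eta$ satisfies
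\begin{equation}\label{eq:theta}
\Theta_k=P_k(y)+O\left((1+|y|)\left(|u|^{-1}+|v|^{-1}\right)\right)\quad\text{on }V^+_{k+1}\cap V^-_{k-1}.
\end{equation}
For $\rho$ large with respect to $\sigma$, this domain contains
\[B_k(\sigma,\rho)=\{|x_k|<\sigma,\ |x_{k+1}|>\rho\},\]
and $G^+_{k+1}-G^-_{k-1}$ is bounded on $B_k(\sigma,\rho)$. By~\eqref{eq:disc}, we may use $t=1/\xi$ and $y$ as coordinates there. Being bounded, $\Theta_k$ extends holomorphically to $t=0$, with $\Theta_k(0,y)=P_k(y)$. In these coordinates, the equation of $\Crit$ is $\partial_y\Theta_k=0$.

\begin{defn}
A \emph{branch of index $k$} is a local irreducible component of the curve $\{\partial_y\Theta_k=0\}$ at a point of $\{t=0\}$, with that point removed. It is \emph{linear} if $\Theta_k$ vanishes identically on it, that is, if $\eta=-\xi$ along it.
\end{defn}

There is at least one branch for each critical point of $P_k$; for maps of small Jacobian, compare the primary components of~\cite{LR}. The goal of this section is the following statement.

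\begin{prop}\label{prop:nonlinear}
Every normalized H\'enon map has a non-linear branch.
\end{prop}

Before proving it, we check that the sets $B_k$ contain all of the critical locus near infinity.

\begin{lem}\label{lem:critical}
Let $\sigma$ be such that $|P_k'(y)|>1$ for all $k$ and all $|y|\geq\sigma$. For $\rho$ large, the sets $B_k(\sigma,\rho)$, $k\in\Z$, are pairwise disjoint, and they cover $\Crit\cap\{G^+G^->M\}$ for some $M=M(\rho)$.
\end{lem}

\begin{proof}
At a point of $B_k(\sigma,\rho)\subset V^+_{k+1}\cap V^-_{k-1}$, the only $n$ with $|x_n|<\sigma$ is $n=k$. This gives the disjointness. Let $p\in\Crit$. Since $|x_n(p)|\to\infty$ as $n\to\pm\infty$, we can choose $k$ for which $|x_k(p)|$ is minimal. We have $G^+G^-=G^+_{k+1}G^-_k=G^+_kG^-_{k-1}$. So by~\eqref{eq:growth}, both $|x_{k+1}|$ and $|x_{k-1}|$ are large at $p$ if $G^+G^-$ is. Regard $\xi$ as a function of $(u,y)$ and $\eta$ as a function of $(v,y)$. Then
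\[\dd\xi\wedge\dd\eta=\xi_u\eta_v\left(P_k'(y)+\frac{\xi_y}{\xi_u}+\frac{\eta_y}{\eta_v}\right)\dd u\wedge\dd y.\]
By~\eqref{eq:diff}, this vanishes only if $|P_k'(y)|\leq1$.
\end{proof}

For the rest of the section we assume, aiming at a contradiction, that \emph{all branches of all indices are linear}.

\begin{lem}\label{lem:power}
For every $k$ we have $P_k(y)=y^{d_k}$. Moreover, for $|y|<1$ and $|u|$ large, $\Theta_k=\varphi^{d_k}$ with $\varphi=y+O(1/u)$ holomorphic.
\end{lem}

\begin{proof}
For $t$ small, including $t=0$, the function $\Theta_k(t,\cdot)$ has $d_k$ zeros and $d_k-1$ critical points in a large fixed disc, counted with multiplicity. By assumption, every critical point is a zero. If there are $\nu$ distinct zeros, they account for $d_k-\nu$ critical points, so $\nu=1$. For $t=0$ this gives $P_k(y)=y^{d_k}$, because $P_k$ is normalized. The unique zero $y_0(t)$ is holomorphic in $t$, and $\Theta_k=(y-y_0(t))^{d_k}(1+O(t))$.
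\end{proof}

\begin{lem}\label{lem:quadratic}
For every $k$ we have $d_k=2$ and $a_{k+1}\neq a_k^2$.
\end{lem}

\begin{proof}
We work at the index $k=0$. To any sequence $(e_n,b_n)_{n\geq1}$, with integers $e_n\geq2$ and $b_n\in\C^*$, associate the polynomials $X_0=y$, $X_1=u$, $X_{n+1}=X_n^{e_n}-b_nX_{n-1}$, and the series
\begin{equation}\label{eq:series}
u\prod_{n\geq1}\left(1-b_n\frac{X_{n-1}}{X_n^{e_n}}\right)^{1/(e_1\cdots e_n)}\in u\,\C[y][[1/u]].
\end{equation}
For $n\geq1$, the polynomial $X_n$ is monic in $u$, of degree $\delta_n=e_1\cdots e_{n-1}$. For $n\geq2$, the quotient $X_{n-1}/X_n^{e_n}$ has order $\delta_{n+1}-\delta_{n-1}$ in $1/u$, and these orders increase strictly with $n$. If $\Xi$ is the series associated with $(d_n,a_n)_{n\geq1}$, then $\xi=\Xi(u,y)$ by~\eqref{eq:product}.

We write the backward recurrence in the same form. Put
\[\eps_0=1,\quad\eps_1=-a_0,\qquad\eps_{n+1}=a_{-n}\eps_n^{d_{-n}},\quad\wt a_n=\eps_n^{d_{-n}}/\eps_{n-1}\quad(n\geq1).\]
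The functions $\wt x_n=\eps_nx_{-n}$ satisfy $\wt x_0=y$, $\wt x_1=u-y^{d_0}$ and $\wt x_{n+1}=\wt x_n^{\,d_{-n}}-\wt a_n\wt x_{n-1}$. Let $\wt\Xi$ be the series associated with $(d_{-n},\wt a_n)_{n\geq1}$. Then~\eqref{eq:product} gives $-\eta=\wt\Xi(\wt x_1,y)$. In particular both series converge for $y$ bounded and $u$ large, and
\begin{equation}\label{eq:difference}
\Theta_0(u,y)=\Xi(u,y)-\wt\Xi(u-y^{d_0},y).
\end{equation}

The two sequences are different. Otherwise $\eps_{n+1}=a_{-n}a_n\eps_{n-1}$ for all $n\geq1$, and by Lemma~\ref{lem:periodic} the sequence $(\eps_n)$ would have a period $L$, which we can take divisible by $N$. We would get $-a_0=\eps_{L+1}=a_0\eps_L^{d_0}=a_0$.

Let $n$ be the first index at which they differ, $m=\min(d_n,d_{-n})$, and $Z=\Xi-\wt\Xi$. The two sequences have the same polynomials $X_0,\dots,X_n$, and the same first $n-1$ factors in~\eqref{eq:series}. The difference of their $n$-th factors has a non-zero multiple of $X_{n-1}/X_n^m$ as its leading term, and the later factors contribute at higher order. Thus, for some $c\neq0$ and uniformly for bounded $y$,
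\[Z=\begin{cases}c\,u^{-M}(1+O(1/u)),\quad M=m\delta_n-\delta_{n-1}-1>0,&\text{if }n\geq2,\\
c\,y\,u^{1-m}(1+O(1/u))+O(u^{2-2m}),&\text{if }n=1.\end{cases}\]
Since $d_0\geq2$, formula~\eqref{eq:difference} shows that $\Theta_0$ and $Z$ have the same value and the same $y$-derivative at $y=0$. So Lemma~\ref{lem:power} gives
\[|\partial_yZ(u,0)|^{d_0}\asymp|Z(u,0)|^{d_0-1}.\]
This is impossible if $n\geq2$, since the left-hand side is then $O(|u|^{-Md_0})$. Hence $n=1$ and $d_0(m-1)\geq2(m-1)(d_0-1)$, which forces $d_0=2$. Shifting indices, all the $d_k$ are equal to $2$. Now $n=1$ means that $a_1\neq\wt a_1=a_0^2$, and the same holds at every index.
\end{proof}

In the quadratic case the leading terms may cancel, and we have to expand further. Define
\[r_k=a_{k+1}/a_k^2\neq1,\qquad S_k=r_k^2r_{k+1},\qquad T_k=1/r_{k-1}.\]

\begin{lem}\label{lem:identities}
For every $k$,
\begin{gather}
(r_k-1)^2+4(S_k+T_k)=0,\label{eq:first}\\
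(r_k-1)^3(2r_k^2+3r_k+2)=4r_kS_k^2(4r_{k+2}+3)-4T_k^2(4/r_{k-2}+3).\label{eq:second}
\end{gather}
\end{lem}

\begin{proof}
Take $k=0$ and keep the notation of the previous proof. Let $u(\xi,y)$ and $\wt u(\xi,y)$ be the solutions of $\Xi(u,y)=\xi$ and $\wt\Xi(\wt u,y)=\xi$. By~\eqref{eq:difference}, in the coordinates $(\xi,y)$,
\[\Theta_0=\wt\Xi(\wt u,y)-\wt\Xi(u-y^2,y)=(y^2-u+\wt u)(1+o(1)).\]
By Lemma~\ref{lem:power}, the zeros of $y\mapsto y^2-u+\wt u$ near $0$ are therefore double.

Set $y=Y/\xi$ with $Y$ bounded, $\tau=\xi^{-3}$, and $z_n=x_n/\xi^{2^{n-1}}$. Write $s=a_1Y/2$, $b=a_2/4$ and $c=a_3/8$. We have $z_4=1+O(\tau^4)$ by~\eqref{eq:series}, and the recurrence reads
\[z_1^2=z_2+2s\tau,\qquad z_2^2=z_3+4b\tau z_1,\qquad z_3^2=z_4+8c\tau^2z_2.\]
So $z_2^2=1+4b\tau z_1+4c\tau^2z_2+O(\tau^4)$. Let $z_1=1+\mu_1\tau+\mu_2\tau^2+\mu_3\tau^3+O(\tau^4)$. Identifying coefficients order by order, we find
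\begin{gather*}
z_2=1+2b\tau+(2bs+2c)\tau^2+(2b\mu_2-4b^2s)\tau^3+O(\tau^4),\\
\mu_1=b+s,\qquad\mu_2=c-\tfrac12(b^2+s^2),\qquad\mu_3=\tfrac12s^3-s\left(c+\tfrac32b^2\right).
\end{gather*}
This is the expansion of $u/\xi$. That of $\wt u/\xi$ is obtained by replacing each $a_n$ with $\wt a_n$. For an expression $X$ in the $a_n$, write $[X]$ for $X$ minus the same expression in the $\wt a_n$. Then
\[\xi^2(y^2-u+\wt u)=Y^2-[\mu_1]-\tau[\mu_2]-\tau^2[\mu_3]+O(\tau^3).\]
The zeros of this function of $Y$ are double. Letting $\tau\to0$, we get $Y^2-[\mu_1]=(Y-Y_0)^2$ with $Y_0=[a_1]/4\neq0$, that is,
\begin{equation}\label{eq:bracket1}
[a_1]^2+4[a_2]=0.
\end{equation}
The critical point near $Y_0$ is $Y_0+\frac\tau2[\mu_2]'(Y_0)+O(\tau^2)$, and the critical value, which must vanish, is
\[-\tau[\mu_2](Y_0)-\tau^2\left(\tfrac14[\mu_2]'(Y_0)^2+[\mu_3](Y_0)\right)+O(\tau^3).\]
Here $[\mu_2]'(Y_0)=-\frac14[a_1^2]Y_0$ and $[\mu_3](Y_0)=\frac1{16}[a_1^3]Y_0^3-\frac1{64}[a_1(4a_3+3a_2^2)]Y_0$. Multiplying the coefficient of $\tau^2$ by $256/Y_0$, we obtain
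\begin{equation}\label{eq:bracket2}
[a_1^2]^2[a_1]+[a_1^3][a_1]^2=4\,[a_1(4a_3+3a_2^2)].
\end{equation}
Finally, the definitions give
\[(a_1,a_2,a_3)=(r_0a_0^2,\ S_0a_0^4,\ S_0^2r_2a_0^8),\qquad(\wt a_1,\wt a_2,\wt a_3)=(a_0^2,\ -T_0a_0^4,\ T_0^2a_0^8/r_{-2}).\]
After division by $a_0^4$ and $a_0^{10}$, equations~\eqref{eq:bracket1} and~\eqref{eq:bracket2} become~\eqref{eq:first} and~\eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonlinear}]
We show that no periodic sequence $(r_k)$ in $\C^*$ satisfies~\eqref{eq:first} and~\eqref{eq:second}. Let $\val\colon\C^*\to\R$ be an extension of the $2$-adic valuation, with $\val(2)=1$.

Suppose first that $\mu=\max_k|\val(r_k)|>0$. Both families of equations are invariant under the substitution $r_k\mapsto1/r_{-k}$, so we may assume that $\val(r_0)=-\mu$. Then $\val(4T_0)>-2\mu$, and~\eqref{eq:first} gives $\val(4S_0)=-2\mu$, that is, $\val(r_1)=-2$. In the same way, $\val(r_{k+1})=-2$ as soon as $r_{k-1}$ and $r_k$ have negative valuation. By induction and periodicity, $\val(r_k)=-2$ for all $k$. Equation~\eqref{eq:first} at the index $1$ can be written
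\[4r_2+3=3-\left(1-\frac1{r_1}\right)^2-\frac4{r_0r_1^2},\]
so $\val(4r_2+3)=1$. For $k=0$, the left-hand side of~\eqref{eq:second} now has valuation $-9$, and the right-hand side has valuation $-11$. This is a contradiction.

Suppose next that $\val(r_k)=0$ for all $k$. We apply the relation $2\val(r_k-1)=2+\val(S_k+T_k)$ three times. It first gives $\val(r_k-1)\geq1$ for all $k$. Then $\val(S_k+T_k)\geq1$, so $\val(r_k-1)\geq3/2$ for all $k$. Then $\val(S_k+T_k)=1$, so $\val(r_k-1)=3/2$. The left-hand side of~\eqref{eq:second} therefore has valuation $9/2$. Since $S_k^2-1$ and $T_k^2-1$ have valuation at least $5/2$, we have $\val(r_kS_k^2-T_k^2)=3/2$. The right-hand side is the sum of $12(r_kS_k^2-T_k^2)$ and a term of valuation at least $4$, so its valuation is $7/2$. This is again a contradiction.
\end{proof}

\section{Regularity of a topological equivalence}\label{sec:regularity}

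From now on $f$, $g$ and $h$ are as in Theorem~\ref{thm:main}. This section establishes the following.

\begin{prop}\label{prop:holomorphic}
The map $h$ is holomorphic or antiholomorphic. If it is holomorphic, then $h^*\wh\omega^\pm=\lambda^\pm\omega^\pm$ for some real numbers $\lambda^\pm>0$.
\end{prop}

We begin by describing how $h$ acts transversally to each foliation.

\begin{lem}\label{lem:transverse}
There are $\lambda^\pm\in\R^*$ and continuous functions $b^\pm\colon(0,\infty)\to\C$ such that, for any local primitives $z^\pm$ of $\omega^\pm$ and $\wh z^\pm$ of $\wh\omega^\pm$, the function
\[\wh z^\pm\circ h-\lambda^\pm z^\pm-b^\pm(G^\pm)\]
is locally constant.
\end{lem}

\begin{proof}
It is enough to treat the sign $+$ and then to apply the result to $f^{-1}$ and $g^{-1}$. The group $\Gamma=\bigcup_k(2\pi i/D_k)\Z$ is countable and dense in $i\R$. Near $p\in W_f$, choose a primitive of the form $z_p=D_k^{-1}\log\xi_k$, so that $\re z_p=G^+$. Choose $\wh z_p$ near $h(p)$ in the same way. In a small flow box, the image of a plaque is a connected subset of a leaf, on which $\wh z_p$ takes countably many values and so is constant. Hence $\wh z_p\circ h=H_p\circ z_p$, where $H_p$ is continuous on a disc centered at $z_p(p)$.

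Let $p,q\in W_f$ and $i\theta\in\Gamma$. By Lemma~\ref{lem:leaves}, the plaques $\{z_p=z\}$ and $\{z_q=z+i\theta\}$ lie on one leaf, so their images do too. Therefore the function
\begin{equation}\label{eq:translation}
z\mapsto H_q(z+i\theta)-H_p(z)
\end{equation}
takes its values in $\wh\Gamma$. Its domain is convex, so it is a purely imaginary constant. By continuity, this remains true for every real $\theta$.

For $q=p$, the constant is a continuous and locally additive function of $\theta$, so it equals $i\lambda\theta$ with $\lambda\in\R$. The number $\lambda$ is locally constant in $p$, hence constant on $W_f$. Thus $H_p(z)=\lambda z+b_p(\re z)$. If $G^+(p)=G^+(q)$, we take $i\theta=z_q(q)-z_p(p)$ in~\eqref{eq:translation} and see that $b_p-b_q$ is constant near $G^+(p)$. Up to additive constants, the $b_p$ therefore glue to a function on the interval $G^+(W_f)=(0,\infty)$.

By invariance of domain $h$ is open, and so is $H_p$. If $\lambda$ were zero, $b_p$ would be an open map from an interval to $\C$. Then $\re b_p$ would be open, hence injective, and $b_p$ would be a homeomorphism from an interval onto an open subset of $\C$. So $\lambda\neq0$.
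\end{proof}

The critical locus relates $b^+$ to $b^-$. The next lemma extracts what we need from that relation.

\begin{lem}\label{lem:twoflows}
Let $\chi(z)=z+\sum_{j\geq1}c_je^{-jz/m}$ converge on a right half-plane, where $m\geq1$ and the $c_j$ are not all zero. Let $H^\pm(z)=l^\pm z+\beta^\pm(\re z)$, with $l^\pm\in\R^*$ and $\beta^\pm$ continuous. Suppose that near every point of the half-plane outside a countable set, there is a biholomorphic germ $\Phi$ such that
\begin{equation}\label{eq:relation}
H^-\circ\chi=\Phi\circ H^+.
\end{equation}
Then $H^+$ and $H^-$ are both holomorphic, or both antiholomorphic, on a right half-plane which depends only on $\chi$.
\end{lem}

\begin{proof}
As $\re z\to+\infty$, we have $\chi'\to1$ and $\chi''/(\chi'-1)$ tends to a negative real number. Shrink the half-plane so that $\chi'\neq0,1$ and $\re\left(\chi''/(\chi'-1)\right)<0$ on it. Let $E$ be the set where $\chi'$ is real. Then $\re\chi''\neq0$ on $E$. It follows that $E$ meets each vertical line, and each level curve of $\re\chi$, in a discrete set. It does meet each vertical line, because $\im\chi'$ is periodic with mean zero on that line.

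Let $z_0\notin E$ be a point near which~\eqref{eq:relation} holds. For small real $\theta$,
\[H^-(\chi(z_0+i\theta))=\Phi(H^+(z_0)+il^+\theta)\]
is real-analytic in $\theta$, and the derivative of $\re\chi(z_0+i\theta)$ at $\theta=0$ is $-\im\chi'(z_0)\neq0$. So $\beta^-$ is real-analytic near $\re\chi(z_0)$. The same argument with $\chi^{-1}$ and $\Phi^{-1}$ shows that $\beta^+$ is real-analytic near $\re z_0$. Every vertical line and every level curve of $\re\chi$ contains such a point $z_0$, so $\beta^+(\re z)$ and $\beta^-(\re\chi(z))$ are real-analytic on the whole half-plane.

Let $A^\pm=\partial H^\pm/\partial z$ and $B^\pm=\partial H^\pm/\partial\bar z$. They depend only on the real part of the variable, and $A^\pm-B^\pm=l^\pm\neq0$. Below, $A^+$ and $B^+$ are evaluated at $\re z$, while $A^-$ and $B^-$ are evaluated at $\re\chi(z)$. Differentiating~\eqref{eq:relation} gives $A^-\chi'=\Phi'A^+$ and $B^-\overline{\chi'}=\Phi'B^+$. Hence, everywhere by continuity,
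\begin{equation}\label{eq:beltrami}
\chi'A^-B^+=\overline{\chi'}A^+B^-.
\end{equation}
At a point of $E$, this says that $A^-B^+=A^+B^-$. Differentiate~\eqref{eq:beltrami} in the vertical direction at that point. Since the derivatives of $\re z$ and $\re\chi$ vanish, we get $\chi''A^-B^+=-\overline{\chi''}A^+B^-$. As $\re\chi''\neq0$, both products are zero. But $A^-$ and $B^-$ do not vanish together, so $A^+B^+=0$ at this value of $\re z$, and thus at every value. Since $A^+-B^+$ is a non-zero constant, continuity implies that $B^+\equiv0$ or $A^+\equiv0$. By~\eqref{eq:beltrami}, $B^-\equiv0$ in the first case and $A^-\equiv0$ in the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holomorphic}]
An injective holomorphic map between surfaces has invertible differential. So a point belongs to $\Crit$ if and only if $(z^+,z^-)$ is injective on none of its neighbourhoods. By Lemma~\ref{lem:transverse}, $(\wh z^+,\wh z^-)\circ h$ factors locally through $(z^+,z^-)$. As $h$ is injective, we get $h(\Crit)\subset\wh\Crit$.

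Take a non-linear branch, of index $k$, as provided by Proposition~\ref{prop:nonlinear}. A Puiseux parametrization gives a locally injective holomorphic map $c$ from a right half-plane to this branch, with $\xi\circ c(z)=e^z$. Since $-\eta=\xi(1-\Theta_k/\xi)$, we have $-\eta\circ c=e^{\chi}$ with $\chi$ as in Lemma~\ref{lem:twoflows}. For $n\in\Z$, the curve $c_n=f^n\circ c$ also lies in $\Crit$. Put $\kappa^+=d^n/D_{k+1}$ and $\kappa^-=d^{-n}D_k$. Then, with a constant $s_0$ independent of $n$,
\[G^+\circ c_n=\kappa^+\re z,\qquad G^-\circ c_n=\kappa^-(\re\chi+s_0).\]
By Lemma~\ref{lem:transverse}, up to additive constants, $\wh z^+\circ h\circ c_n=H^+$ and $\wh z^-\circ h\circ c_n=H^-\circ\chi$, where
\[H^+(z)=\lambda^+\kappa^+z+b^+(\kappa^+\re z),\qquad H^-(z)=\lambda^-\kappa^-z+b^-\left(\kappa^-(\re z+s_0)\right).\]
These functions are nowhere locally constant, and $h\circ c_n$ is a locally injective map to the curve $\wh\Crit$. So for $z$ outside a countable set, $h(c_n(z))$ is a smooth point of $\wh\Crit$ at which both $\wh z^+$ and $\wh z^-$ are local coordinates on $\wh\Crit$. The change from one coordinate to the other is a germ $\Phi$ satisfying~\eqref{eq:relation}.

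Lemma~\ref{lem:twoflows} now gives $s_1$, independent of $n$, with the following property. On the half-lines $(\kappa^+s_1,\infty)$ and $(\kappa^-(s_1+s_0),\infty)$ respectively, either both $b^\pm(s)$ are constant, or both $b^\pm(s)+2\lambda^\pm s$ are constant. The half-lines overlap as $n$ varies, so the same alternative holds for all $n$. Letting $n\to-\infty$ and $n\to+\infty$, we see that it holds on $(0,\infty)$.

Thus, up to constants, either $\wh z^\pm\circ h=\lambda^\pm z^\pm$ everywhere, or $\wh z^\pm\circ h=-\lambda^\pm\overline{z^\pm}$ everywhere. Since $h$ is open, it follows that $(\wh z^+,\wh z^-)$ is injective near $h(p)$ whenever $p\notin\Crit$, hence a system of coordinates. So $h$ is holomorphic on $W_f\setminus\Crit$ in the first case, and antiholomorphic in the second. Being continuous, it is so on $W_f$. In the first case $\wh G^\pm\circ h-\lambda^\pm G^\pm$ is constant, and $\lambda^\pm>0$ because $G^\pm$ is unbounded and $\wh G^\pm$ is positive.
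\end{proof}

\section{Reconstruction of the H\'enon map}\label{sec:reconstruction}

Here we finish the proof of Theorem~\ref{thm:main}. If $h$ is antiholomorphic, we compose it with complex conjugation and conjugate the coefficients of $g$. So we assume that $h$ is holomorphic. By Proposition~\ref{prop:holomorphic}, the functions $\wh G^\pm\circ h-\lambda^\pm G^\pm$ are constant. We first match the factors of $f$ with factors of $g$, one at a time.

\begin{lem}\label{lem:factor}
For every $k$ there are an integer $j=j(k)$ and numbers $\alpha_{k+1},\gamma_k\in\C^*$ such that
\begin{equation}\label{eq:factor}
\wh P_j(\gamma_ky)=\alpha_{k+1}P_k(y).
\end{equation}
Moreover, for every $\sigma$ and for $\rho$ large, $h$ maps $B_k(\sigma,\rho)$ into $\wh V^+_{j+1}\cap\wh V^-_{j-1}$, and there
\[\wh\xi_{j+1}\circ h=\alpha_{k+1}\xi_{k+1},\qquad\wh a_j\,\wh\eta_{j-1}\circ h=\alpha_{k+1}a_k\eta_{k-1},\qquad\wh x_j\circ h=\gamma_kx_k+O(1/x_{k+1}).\]
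\end{lem}

\begin{proof}
We may take $\sigma$ large. Choose a branch of index $k$. Along it $G^+$ and $G^-$ tend to infinity, and so do $\wh G^\pm\circ h$. By Lemma~\ref{lem:critical} for $g$ and by connectedness, the end of the branch is mapped into a single set $\wh B_j$. For some $r^\pm>0$, the functions
\[\wh G^+_{j+1}\circ h-r^+G^+_{k+1}\qquad\text{and}\qquad\wh G^-_{j-1}\circ h-r^-G^-_{k-1}\]
are constant. Both $G^+_{k+1}-G^-_{k-1}$ and $(\wh G^+_{j+1}-\wh G^-_{j-1})\circ h$ are bounded along the branch, so $r^+=r^-=:r$. The second difference is then bounded on all of $B_k(\sigma,\rho)$. Since $\wh G^-_j\leq\wh G^-_{j-1}$ and $\wh G^+_j\leq\wh G^+_{j+1}$, Lemma~\ref{lem:locate} shows that $h(B_k(\sigma,\rho))\subset\wh V^+_{j+1}\cap\wh V^-_{j-1}$ for $\rho$ large.

Use the abbreviations of Section~\ref{sec:critical}, at the index $k$ for $f$ and at the index $j$ for $g$. On the connected set $B_k(\sigma,\rho)$ we have $\dd\log(\wh\xi\circ h)=r\,\dd\log\xi$, and likewise for $\eta$. This set contains a loop along which $\xi$ winds once, so $r$ is an integer. Along the branch, $\eta/\xi$ and $(\wh\eta/\wh\xi)\circ h$ tend to $-1$. Hence $\wh\xi\circ h=\alpha\xi^r$ and $-\wh\eta\circ h=\alpha(-\eta)^r$ with the same constant $\alpha$, and
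\begin{equation}\label{eq:thetah}
\wh\Theta_j\circ h=\alpha\left(\xi^r-(\xi-\Theta_k)^r\right)=\alpha r\xi^{r-1}(P_k(y)+o(1)).
\end{equation}

Suppose that $r\geq2$. For $c$ large, consider the disc $\{\xi=c,\ |y|\leq\sigma/2\}$. On its boundary, $\wh\Theta_j\circ h$ is large and has winding number $d_k$. By~\eqref{eq:theta} for $g$, the function $\wh y\circ h$ is large there too, and its $\wh d_j$-th power has the same winding number. So $\wh y\circ h$ vanishes somewhere in the disc. Applying this to $c$ and to $e^{2\pi i/r}c$, we find two distinct points whose images both satisfy $\wh\xi=\alpha c^r$ and $\wh y=0$. By~\eqref{eq:disc} these images coincide, which contradicts the injectivity of $h$.

So $r=1$, and we put $\alpha_{k+1}=\alpha$. By~\eqref{eq:thetah} and~\eqref{eq:theta}, $\wh y\circ h$ is bounded on $B_k(\sigma,\rho)$. It extends holomorphically to $t=0$, where it takes a value $\ell(y)$ such that $\wh P_j\circ\ell=\alpha P_k$. As $\sigma$ is arbitrary, $\ell$ is a non-constant entire function. For fixed $t\neq0$, the function $\wh\xi\circ h$ is constant, so $\wh y\circ h$ is injective in $y$ by~\eqref{eq:disc}. By Hurwitz's theorem $\ell$ is injective, hence affine. Since $P_k$ and $\wh P_j$ are normalized, $\ell(y)=\gamma_ky$.
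\end{proof}

The lemma gives $\wh d_{j(k)}=d_k$ and $\lambda^+\wh D_{j(k)+1}=D_{k+1}$. Therefore
\[\lambda^+\wh D_{j(k)}=D_k=\lambda^+\wh D_{j(k-1)+1},\]
and $j(k)=j(k-1)+1$. After a shift of the indices of $g$, which is a polynomial change of coordinates, we may assume that $j(k)=k$. Then $\wh d_k=d_k$, and $\wh G_k^\pm\circ h-G_k^\pm$ is constant for every $k$. Put $\beta_{k-1}=\alpha_{k+1}a_k/\wh a_k$.

\begin{lem}\label{lem:constants}
For every $k$ we have $\alpha_k=\beta_k=\gamma_k$.
\end{lem}

\begin{proof}
For $\rho$ large, consider
\[E_k(\rho)=\left\{|x_{k\pm1}|>\rho,\ |x_{k\pm1}|\geq|x_k|\right\}\subset V^+_{k+1}\cap V^-_{k-1},\]
where both signs are imposed. In the coordinates $(x_{k+1},x_k)$, its slice over each value of $x_k$ is the complement of two discs. So $E_k(\rho)\cap\{|x_k|\geq\sigma\}$ is connected for every $\sigma\geq0$. By~\eqref{eq:growth}, we have $G_k^-\leq G^+_{k+1}+C$ and $G_k^+\leq G^-_{k-1}+C$ on $E_k(\rho)$. Lemma~\ref{lem:locate} then gives $h(E_k(\rho))\subset\wh V^+_{k+1}\cap\wh V^-_{k-1}$. The ratios $(\wh\xi_{k+1}\circ h)/\xi_{k+1}$ and $(\wh\eta_{k-1}\circ h)/\eta_{k-1}$ are locally constant, so Lemma~\ref{lem:factor} yields
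\begin{equation}\label{eq:onE}
\wh\xi_{k+1}\circ h=\alpha_{k+1}\xi_{k+1},\qquad\wh\eta_{k-1}\circ h=\beta_{k-1}\eta_{k-1}\qquad\text{on }E_k(\rho).
\end{equation}
In particular $\wh\Theta_k\circ h=\alpha_{k+1}\Theta_k$ there. By~\eqref{eq:theta}, the function $w=(\wh x_k\circ h)/x_k$ satisfies $w^{d_k}\to\alpha_{k+1}$ uniformly as $x_k\to\infty$ in $E_k(\rho)$. So for $\sigma$ large, $w$ stays close to one and the same $d_k$-th root of $\alpha_{k+1}$ on the connected set $E_k(\rho)\cap\{|x_k|\geq\sigma\}$.

We let a point go to infinity in this set in three ways. Outside a compact set, the cone $\Sigma_k=\{|x_{k-1}|=|x_k|\}$ is contained in $E_{k-1}(\rho)\cap E_k(\rho)$. By~\eqref{eq:close} and by~\eqref{eq:onE} at the index $k-1$, we have $w\to\alpha_k$ along $\Sigma_k$. Using the index $k+1$, we have $w\to\beta_k$ along $\Sigma_{k+1}$. By Lemma~\ref{lem:factor}, we have $w\to\gamma_k$ when $|x_k|=\sigma$ and $x_{k+1}\to\infty$. All three limits are $d_k$-th roots of $\alpha_{k+1}$, the last one by~\eqref{eq:factor}. Hence they are equal.
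\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:factor} and~\ref{lem:constants},
\[\wh P_k(\alpha_ky)=\alpha_{k+1}P_k(y),\qquad\wh a_k\alpha_{k-1}=a_k\alpha_{k+1},\qquad k\in\Z.\]
In view of~\eqref{eq:rec}, the linear map $\psi(x,y)=(\alpha_1x,\alpha_0y)$ satisfies $\wh x_k\circ\psi=\alpha_kx_k$ for all $k$. Since $\alpha_{k+1}=\alpha_k^{d_k}=(\wh a_k/a_k)\alpha_{k-1}$, Lemma~\ref{lem:periodic} provides a common multiple $L$ of $N$ and $\wh N$ with $\alpha_L=\alpha_0$ and $\alpha_{L+1}=\alpha_1$. This means that $\psi\circ f^{L/N}=g^{L/\wh N}\circ\psi$.

It remains to see that $h=\psi$. Let $p\in\Sigma_1$ be far from the origin. Both $h(p)$ and $\psi(p)$ lie in $\wh V_1^+\cap\wh V_0^-$. By~\eqref{eq:onE} and~\eqref{eq:product}, the map $(\wh\xi_1,\wh\eta_0)$ takes the value $(\alpha_1\xi_1(p),\alpha_0\eta_0(p))$ at both points. By~\eqref{eq:close}, $h(p)$ thus lies in a ball of radius $o(\norm p)$ around $\psi(p)$. On that ball $(\wh\xi_1,\wh\eta_0)$ is injective, because its differential is close to the identity by~\eqref{eq:diff}. So $h=\psi$ on a piece of real hypersurface, and hence on the connected set $W_f$.
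\end{proof}

\section{Quasiconformal conjugacies}\label{sec:qc}

In this last section we show that the conjugacies of Theorems~\ref{thm:qc} and~\ref{thm:coarse} preserve the foliations. Their hypotheses are not invariant under polynomial changes of coordinates. So we write a loxodromic automorphism as $f=\Psi\circ f_0\circ\Psi^{-1}$, where $\Psi$ is a polynomial automorphism and $f_0$ is a normalized H\'enon map, to which the notation of Section~\ref{sec:bottcher} refers.

\begin{lem}\label{lem:lines}
Every complex line is contained in $W_f$ outside a compact set. Consequently, a polynomial which is $O\left((1+\norm p)^\alpha\right)$ on $W_f$, with $\alpha\geq0$, has degree at most $\alpha$.
\end{lem}

\begin{proof}
Restrict the polynomials $x_n\circ\Psi^{-1}$ to the line, and choose $k$ for which the degree is minimal. Two consecutive polynomials cannot both be constant, so those of index $k\pm1$ are non-constant. The end of the line is therefore mapped by $\Psi^{-1}$ into $V^+_{k+1}\cap V^-_{k-1}$.
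\end{proof}

\begin{lem}\label{lem:direction}
Let $p\in U^+$, and let $v,w$ be non-zero tangent vectors at $p$ with $\omega^+(v)=0$ and $\omega^+(w)\neq0$. As $n\to+\infty$,
\[\norm{Df^n_pw}\asymp d^n\norm{f^n(p)},\qquad\norm{Df^n_pv}=o\left(\norm{f^n(p)}\right).\]
If $f$ is a H\'enon map, then $\norm{Df^n_pv}/\norm{Df^n_pw}=\norm{f^n(p)}^{-2+o(1)}$.
\end{lem}

\begin{proof}
Let $Q$ be a non-constant polynomial. Relation~\eqref{eq:rec} expresses $x_j^{d_j}$ by terms of lower total degree in the $x_i$. Hence $Q$ is a linear combination of monomials $\prod_jx_j^{e_j}$ with $0\leq e_j<d_j$; for quadratic maps, these monomials were used by Bousch~\cite{Bou}. Their weights $\sum_je_jD_j$ are pairwise distinct, by uniqueness of mixed radix expansions. On the escaping set of $f_0$, a monomial of weight $e$ composed with $f_0^n$ is equivalent to $\prod_j\xi_{j+nN}^{e_j}$, whose modulus is $\exp(ed^nG^+)$. The monomial of largest weight $e>0$ therefore dominates, locally uniformly, and
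\[\frac{\dd(Q\circ f_0^n)}{Q\circ f_0^n}=ed^n\omega^++o(1).\]
Applying this to the two components of $\Psi$ gives the first two estimates.

If $f$ is a H\'enon map, we can take $\Psi$ affine, and so assume that $f=f_0$. The same formula for $Q=x$ and $Q=y$ shows that the direction of $Df^n_pw$ tends to that of the $x$-axis. By~\eqref{eq:diff}, the direction of $Df^n_pv$ tends to that of the $y$-axis. So $\norm{Df^n_pv}\norm{Df^n_pw}\asymp|\det Df|^n$. The last estimate follows, since $\log\norm{f^n(p)}\asymp d^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
A locally quasiconformal homeomorphism between domains of $\R^4$ belongs to the Sobolev space $W^{1,4}_{\mathrm{loc}}$ and is differentiable almost everywhere, with invertible differential. If it is quasiconformal, then $K(p)=\norm{Dh_p}\norm{(Dh_p)^{-1}}$ is essentially bounded; see~\cite{Vai}. For almost every $p\in W_f$, differentiability, invertibility and the assumed bound on $K$ hold along the whole orbit of $p$. Take $v$ and $w$ at such a point as in Lemma~\ref{lem:direction}. Since $Dg^n\circ Dh_p=Dh_{f^n(p)}\circ Df^n_p$, under either hypothesis of the theorem we have
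\[\frac{\norm{Dg^n(Dh_pv)}}{\norm{Dg^n(Dh_pw)}}\leq K(f^n(p))\,\frac{\norm{Df^n_pv}}{\norm{Df^n_pw}}\longrightarrow0.\]
Lemma~\ref{lem:direction} for $g$ then forces $\wh\omega^+(Dh_pv)=0$. So in a flow box of $\F_f^+$, the weak derivatives of the continuous function $\wh z^+\circ h$ along the plaques vanish, and this function is constant on every plaque. Thus $h$ sends leaves of $\F_f^+$ into leaves of $\F_g^+$. The inverse of a H\'enon map is linearly conjugate to a H\'enon map, so the same argument applies to $f^{-1}$ and $g^{-1}$.

By Theorem~\ref{thm:main}, $h$ or its complex conjugate is the restriction of a polynomial automorphism $\psi$. Then $K=\norm{D\psi}^2/|\det D\psi|$, and the determinant is constant. By Lemma~\ref{lem:lines}, the entries of $D\psi$ have degree less than $1$, so $\psi$ is affine. Finally, a homeomorphism of $\C^2$ conjugating $f$ to $g$ preserves the boundedness of orbits, so it maps $W_f$ onto $W_g$.
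\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
After affine changes of coordinates, $f$ and $g$ are normalized. Let $p$ and $q$ lie on one leaf of $\F_f^+$. By~\eqref{eq:close}, $x_k-\xi_k\to0$ at each of these points as $k\to+\infty$. So $\norm{f^n(p)-f^n(q)}\to0$ by Lemma~\ref{lem:leaves}, and $\norm{g^n(h(p))-g^n(h(q))}$ is bounded for $n\geq0$. It follows that
\[w_n=\wh\xi_{1+n\wh N}(h(p))\big/\wh\xi_{1+n\wh N}(h(q))\]
tends to $1$. But $w_{n+1}=w_n^{\wh d}$, and $1$ is a repelling fixed point of $w\mapsto w^{\wh d}$. Hence $w_n=1$ for large $n$, and $h(p)$ and $h(q)$ lie on one leaf of $\F_g^+$. The same holds for the backward foliations. By Theorem~\ref{thm:main}, $h$ agrees on $W_f$ with a polynomial or antipolynomial conjugacy. This map has linear growth on $W_f$, so it has degree one by Lemma~\ref{lem:lines}.
\end{proof}

\end{document}
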